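\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ko}{\mathfrak{k}_0}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\io}{\iota}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\pa}{\partial}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
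\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{\rm\bf Remark}
\newtheorem{example}[theorem]{\rm\bf Example}

\title{Fried's conjecture near hyperbolic manifolds -- the generic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Si$ be a closed oriented hyperbolic manifold of dimension $n+1\geq 3$,
$X_0$ the generator of its geodesic flow and $\rho$ a unitary representation
of $\pi_1(\Si)$. For acyclic $\rho$, Fried's conjecture identifies the value
at zero of the Ruelle zeta function of an Anosov flow with the Reidemeister
torsion. Near $X_0$ this is known for $n=2$. We prove it in all dimensions
for an open and dense set of vector fields near $X_0$. For arbitrary $\rho$
we determine the order of vanishing at zero for generic contact flows near
$X_0$, which confirms there a conjecture of Ceki\'c, Delarue, Dyatlov and
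Paternain. The proofs use contractions of tractor fields on the conformal
sphere and polynomials in Casimir operators.
\end{abstract}

\maketitle

\section{Introduction}

The Ruelle zeta function counts the closed orbits of a flow. Let $X$ be an
Anosov vector field with orientable stable bundle on a closed manifold $M$,
and let $\rho$ be a unitary representation of $\pi_1(M)$. Then
$$
\zeta_X(\la)=\prod_\gamma\det\bigl(1-\rho(\gamma)e^{-\la T_\gamma}\bigr),
$$
where $\gamma$ runs over the primitive closed orbits and $T_\gamma$ is the
period. The product converges for large $\operatorname{Re}\la$ and continues
meromorphically to $\bbC$ \cite{GLP,DZ1}. We are interested in how much of
its behaviour at $\la=0$ is determined by topology.

In this article $M$ is the unit tangent bundle of a closed oriented
hyperbolic manifold $\Si$ of dimension $n+1$, and $X$ is close to the
geodesic vector field $X_0$. Assume first that $\rho$ is acyclic, i.e.\
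$H^*(M,\rho)=0$. For $X=X_0$, Fried \cite{Fr1} proved
\begin{equation}\label{fried}
|\zeta_X(0)|=\tau_\rho(M),
\end{equation}
where $\tau_\rho$ is the Reidemeister torsion. He conjectured that such a
formula holds for much more general flows \cite{Fr2}. It was established for
locally symmetric spaces in \cite{MS,Sh}, and for large classes of Anosov
flows in dimension three in \cite{SM,DGRS}. Dang, Guillarmou, Rivi\`ere and
Shen \cite{DGRS} also showed that $\zeta_X(0)$ is locally constant as long as
zero is not a Pollicott--Ruelle resonance of $X$ on differential forms. They
verified this condition for $X_0$ when $n=2$, and so obtained \eqref{fried}
near hyperbolic $3$--manifolds. In higher dimensions certain nonzero
eigenvalues of Laplacians on $\Si$ produce a resonance at zero, see Example
\ref{exquant}, and the argument stops.

If $\rho$ is not acyclic, the first question is the order of $\zeta_X$ at
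zero. For surfaces and trivial $\rho$ it equals $-\chi(\Si)$ \cite{DZ2}.
Ceki\'c, Delarue, Dyatlov and Paternain \cite{CDDP} found that for $n=2$ it
can jump when $X_0$ is perturbed. They conjectured that a generic contact
Anosov flow in dimension $2n+1$ has only those resonant forms at zero which
are forced by cohomology. This gives the order
\begin{equation}\label{order}
\sum_{k=0}^n(-1)^{k+n}(n+1-k)\dim H^k(M,\rho).
\end{equation}
They proved it for $n=2$ and trivial $\rho$ along generic perturbations of
$X_0$.

\vspace{1ex}

We treat both questions in all dimensions. The main result is Theorem
\ref{main}: for acyclic $\rho$, formula \eqref{fried} holds on an open and
dense subset of a neighbourhood of $X_0$ in the space of all smooth vector
fields. Theorem \ref{contact} proves the conjecture of \cite{CDDP}, for every
unitary $\rho$, in a neighbourhood of the contact form of $X_0$.

The method has an analogue in conformal geometry. \v Silhan \cite{Si} constructs the
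conformally invariant quantization by lifting two sections to tractor
bundles and contracting the lifts. A polynomial in the Casimir operator
\cite{CS} governs the construction, and the result is nondegenerate away
from a set of critical weights. Resonant and coresonant states of $X_0$ are
slots of tractor fields on the conformal sphere at infinity, and the first
variation of a resonance is a contraction of two such fields. We show that
this contraction is injective (Theorem \ref{pair}). Therefore any polynomial
in the Casimir operators without constant term can be realized, up to small
triangular corrections, as the first variation of the flow. Acyclicity
excludes the critical weights, so we can choose an invertible polynomial and
remove the resonance. The same polynomial shows that $|\zeta_X(0)|$ does not
change in the process. The critical weights are discussed in Section
\ref{scrit}.

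Our statements are generic and local. We do not prove \eqref{fried} for every
flow near $X_0$, and our perturbations need not come from Riemannian metrics.

\section{Resonant states and tractor calculus}

\subsection{Notation and background.}
Let $n\geq2$, $G=SO_0(n+1,1)$ and $\Si=\Ga\backslash\mathbb{H}^{n+1}$, where
$\Ga\subseteq G$ is a torsion--free cocompact lattice. The Lie algebra of $G$
is graded as $\g=\g_{-1}\oplus\g_0\oplus\g_1$ with $\g_0=\ko\oplus\bbR E$.
Here $E$ is the grading element and $\ko$ is the Lie algebra of $K_0=SO(n)$.
We write $G_0$, $P$ and $P'$ for the connected subgroups with Lie algebras
$\g_0$, $\p=\g_0\oplus\g_1$ and $\g_{-1}\oplus\g_0$. Thus $G/P$ is the
conformal sphere $S^n$. Elements of $\g$ act on $\cD'(G)$ as left invariant
vector fields. We have $M=\Ga\backslash G/K_0$ and we put $X_0=-E$, so the
weak unstable leaves are the images of the cosets $gP$.

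Fix $\rho:\Ga\to U(r)$. Forms on $M$ take values in the corresponding flat
bundle, $d$ is the coupled exterior derivative and $L_X=d\io_X+\io_Xd$. By
the Gysin sequence, $\rho$ is acyclic on $M$ if and only if it is acyclic on
$\Si$. In that case $\chi(\Si)=0$, so $n$ is even. Neighbourhoods refer to
the $C^\infty$ topology. We shall use the following known results.

\smallskip
(R1) \cite{DZ1,DG}. Suppose an Anosov flow is lifted to a vector bundle, with
generator $L_X$. Then $(L_X+\la)^{-1}$ continues meromorphically from large
$\operatorname{Re}\la$ to $\bbC$, and its poles are the \emph{resonances}.
The residue at $\la$ is a projector of finite rank. Its range, the space of
\emph{generalized resonant states}, consists of the distributions killed by a
power of $L_X+\la$ whose wave front set is conormal to the weak unstable
leaves. Integration pairs this space perfectly with the analogous space of
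\emph{coresonant} states, defined by $-X$ and the dual bundle. If the flow
preserves a volume and the lift is unitary, there is no resonance with
$\operatorname{Re}\la>0$.

\smallskip
(R2) \cite{Bo}, \cite[Section 4]{CDDP}. Fix a small closed disc centred at
$0$ which contains no nonzero resonance of $X_0$ on forms. For $X$ near $X_0$
no resonance lies on its boundary. Let $\Pi_X$ be the sum of the projectors
for the resonances in the disc, and $C_X=\bigoplus C_X^k$ its range. Then
$\Pi_X$ depends smoothly on $X$. More precisely, for each $m$ it is of class
$C^m$ near $X_0$ in anisotropic Sobolev spaces independent of $X$. In
particular, $\dim C_X^k$ is constant, and pairings of resonant with
coresonant states can be differentiated by the Leibniz rule.

\smallskip
(R3) \cite{DR}. The projector $\Pi_X$ commutes with $d$ and $\io_X$. The
complex $(C_X,d)$ computes $H^*(M,\rho)$, and $(C_X,\io_X)$ is exact. We put
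$C_X^\circ=C_X\cap\ker\io_X$.

\smallskip
(R4) \cite{DZ1,DGRS}. On the disc we have
\begin{equation}\label{factor}
\zeta_X(\la)^{(-1)^n}=\zeta_X^\flat(\la)\prod_k
\det\bigl(\la+L_X|_{C_X^{\circ k}}\bigr)^{(-1)^k}
\end{equation}
with $\zeta^\flat_X$ holomorphic and nowhere zero. Along smooth families of
vector fields, $\zeta_X$ varies continuously on the boundary of the disc.
Hence so does $\zeta_X^\flat(0)$, by the Cauchy formula.

\smallskip
(R5) \cite[Theorem 2]{DGRS}. The Anosov vector fields for which zero is not a
resonance on forms constitute an open set, and $\zeta_X(0)$ is locally
constant on it.

\smallskip
(R6) \cite{Fr1}. For acyclic $\rho$, formula \eqref{fried} holds for $X_0$.
(This also fixes our normalization of the torsion.)

\subsection{Resonant states as tractors}
For an integer $w$, let $\cJ_w$ be the space of $\rho$--equivariant,
$K_0$--finite distributions $U:G\to\bbC^r$ which are killed by a power of
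$E-w$ and whose wave front set annihilates $\p$. The isotypic parts of
$\cJ_w$ correspond to generalized resonant states at $\la=w$ on the bundles
associated to representations of $K_0$. By (R1) they have finite dimension,
and $\cJ_w=0$ for $w>0$. Since $\g_j\cJ_w\subseteq\cJ_{w+j}$, the sum
$\cJ=\bigoplus\cJ_w$ is a $\g$--module and each of its elements lies in a
finite dimensional $\p$--submodule. (This is the band structure of
\cite{DFG,KW}.)

Define $N:\cJ\to\cJ$ by $N=E-w$ on $\cJ_w$. It commutes with $\g$, so
$$
\cK=\ker N,\qquad \cQ=\cJ/N\cJ
$$
are $\g$--modules, and $E$ is diagonalizable on both. Using $P'$ and $\rho^*$
we define $\cJ'$ and $\cK'$ in the same way. The wave front conditions allow
us to multiply elements of $\cJ$ with elements of $\cJ'$. Integration over
$\Ga\backslash G$ then pairs $\cQ$ with $\cK'$, perfectly on isotypic parts.

For a subquotient $\cW$ of $\cJ$ put
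$$
C(\cW)=\bigoplus_w\bigl(\cW_w\otimes\La_{-w}\bigr)^{K_0},
$$
where $\La_{-w}\subseteq\La(\g/\ko)^*$ is the eigenspace of $E$ with
eigenvalue $-w$. This is a finite dimensional subcomplex of the
Chevalley--Eilenberg complex of $\cW$, and $\cW\mapsto C(\cW)$ is an exact
functor. Lifting forms to $G$ we get
$$
C_{X_0}=C(\cJ),\qquad L_{X_0}=-N.
$$
So $C(\cK)$ and $C(\cQ)$ are the kernel and the cokernel of $L_{X_0}$ on
$C_{X_0}$.

Now take a finite dimensional $\p$--submodule of $\cK$ and let
$\bbT\subseteq\cD'(G)$ be the span of the scalar components of its elements.
We call $\bbT$ a \emph{resonant module}; \emph{coresonant modules} $\bbT'$
are defined by $\cK'$. The group $P$ acts on $\bbT$ by right translations.
This representation is rational, because $\g_1$ acts nilpotently and $E$ is
diagonalizable with integer eigenvalues. Left translations give a commuting
action $h:\Ga\to GL(\bbT)$. As $\rho$ is unitary, the closure $H$ of $h(\Ga)$
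is compact.

Consider the filtered bundle $\cT=G\times_P\bbT$ over $S^n$. We call it a
tractor bundle, in the wide sense which includes the weighted subquotients
used in \cite{Si}. The inclusion $\bbT\subseteq\cD'(G)$ is a distributional
section $F$ of $\cT^*$, namely
$$
\langle F(g),U\rangle=U(g),\qquad U\in\bbT.
$$
This tractor field is invariant under $\Ga$, which acts through
$\gamma\mapsto(\gamma,h(\gamma))\in G\times H$. We trivialize $\cT$ over the
chart $\bbR^n=\g_{-1}$ by $x\mapsto\exp x$, and speak of polynomial and
rational sections accordingly. The group $G\times H$ acts on rational
sections by rational formulae.

\section{Tractor construction of the perturbation}

The construction has three steps. We study the contraction of two tractor
fields, use it to turn a Casimir polynomial into a vector field, and then
follow $\zeta_X(0)$ along the resulting perturbation.

\subsection{The contraction of two tractor fields}

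\begin{lemma}\label{indep}
Let $s$ be a polynomial section of $\cT$. If $\langle F,s\rangle$ vanishes on
a nonempty open subset of $\bbR^n$, then $s=0$.
\end{lemma}

\begin{proof}
For a nonempty open $O\subseteq S^n$, let $\cR(O)$ be the set of rational
sections $s$ such that $\langle F,s\rangle=0$ on the complement in $O$ of a
proper algebraic subset. This is a vector space of dimension at most
$\dim\bbT$ over the field of rational functions, and it can only grow when
$O$ shrinks. Call $O$ \emph{maximal} if $\dim\cR(O)$ is the largest possible.
Two maximal sets which meet have the same space $\cR(O)$, and $\Ga$ permutes
the maximal sets.

Let $O_1$ and $O_2$ be maximal. Since $\Ga$ is cocompact, some $\gamma\in\Ga$
has its repelling fixed point in $O_1$. Then $\gamma^jO_1$ meets both $O_1$
and $O_2$ for large $j$. Hence all maximal sets give the same space $\cR$,
which is therefore $\Ga$--invariant. We need to show $\cR=0$.

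The stabilizer of $\cR$ in $G\times H$ is given by polynomial equations and
contains the graph of $h$. Its projection to $G$ is closed, has finitely many
components and contains $\Ga$. So it equals $G$ by the Borel density theorem.
By the Levi decomposition, the Lie algebra of the stabilizer contains the
graph of a homomorphism from $\g$ to the Lie algebra of $H$. This
homomorphism vanishes, as $\g$ is simple and noncompact. Thus $\cR$ is
invariant under $G\times\{1\}$, and consequently also under
$\{1\}\times h(\Ga)$.

Outside a proper algebraic subset, $\cR$ defines a subbundle of $\cT$. By
$G$--invariance this extends to a homogeneous subbundle
$\cT_0=G\times_P\bbT_0$, where $\bbT_0\subseteq\bbT$ is stable under $P$ and
$h(\Ga)$. The support of $F|_{\cT_0}$ is a proper closed $\Ga$--invariant
subset of $S^n$. It is empty because all $\Ga$--orbits are dense. So every
element of $\bbT_0$ is the zero distribution, and $\cR=0$.
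\end{proof}

\begin{theorem}\label{pair}
(i) For a resonant module $\bbT$ and a coresonant module $\bbT'$, the
multiplication $\bbT\otimes\bbT'\to\cD'(G)$ is injective.\\
(ii) If $\rho$ is irreducible, the contraction
$$
\cK\otimes\cK'\longrightarrow\cD'(\Ga\backslash G),\qquad
U\otimes U'\mapsto U\cdot U'=\sum_{\mu=1}^rU_\mu U'_\mu
$$
is injective.
\end{theorem}

\begin{proof}
(i) For small $x\in\g_{-1}$ and $y\in\g_1$, the Gauss decomposition gives
$\exp(-y)\exp(x)=p'p^{-1}$ with $p\in\exp\g_1$ and $p'\in P'$. Both factors
are rational in $(x,y)$ and equal to $1$ at the origin. Put
$$
g(x,y)=\exp(x)\,p(x,y)=\exp(y)\,p'(x,y).
$$
Then $(x,y,l)\mapsto g(x,y)l$, $l\in G_0$, are coordinates near $1\in G$. In
these coordinates the image of $\theta\in\bbT\otimes\bbT'$ is the tractor
contraction
$$
\bigl\langle F(x)\otimes F'(y),\,(pl\otimes p'l)\,\theta\bigr\rangle .
$$
Assume it vanishes. It is smooth in $l$, so we may put $l=1$. After clearing
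denominators, $(p\otimes p')\theta$ becomes a polynomial in $(x,y)$, that is,
a finite sum $\sum s_i(x)\otimes s_i'(y)$ of products of polynomial sections.
We obtain $\sum\langle F,s_i\rangle\otimes\langle F',s'_i\rangle=0$ on a
product $O\times O'$ of open sets. By Lemma \ref{indep} and its analogue for
$P'$, the maps $s\mapsto\langle F,s\rangle|_O$ and
$s'\mapsto\langle F',s'\rangle|_{O'}$ are injective. So is
$\cD'(O)\otimes\cD'(O')\to\cD'(O\times O')$. Hence $(p\otimes p')\theta=0$
and $\theta=0$.

(ii) If $U^1,\dots,U^m\in\cK$ are linearly independent, then so are all
their components $U^a_\mu$, by Schur's lemma. The same holds in $\cK'$, and
we apply (i).
\end{proof}

\subsection{The Casimir polynomial}
Let $\cZ_+$ be the space of central elements of the enveloping algebra
$U(\g)$ which act by zero on the trivial representation. These are the
polynomials without constant term in the Casimir operators of all orders.

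\begin{lemma}\label{noncrit}
If $\rho$ is acyclic, some $z\in\cZ_+$ is invertible on $C(\cJ)$, and hence
on $C(\cW)$ for every subquotient $\cW$ of $\cJ$.
\end{lemma}

\begin{proof}
There are finitely many joint eigenvalues of $\cZ_+$ on $C(\cJ)$, and each is
a linear functional on $\cZ_+$. It suffices to show that none of them is
zero. Otherwise $\cZ_+$ kills a nonzero $\rho$--equivariant distribution on
$G$. Convolving with a test function, we see that $\cZ_+$ kills a nonzero
smooth vector of $L^2(\Ga\backslash G,\rho)$. So some irreducible summand of
this space has the infinitesimal character of the trivial representation.
Every such representation of $SO_0(n+1,1)$ has nonzero
$(\g,SO(n+1))$--cohomology \cite[VI.4]{BW}. Matsushima's formula
\cite[Chapter VII]{BW} now gives $H^*(\Si,\rho)\neq0$, a contradiction.
\end{proof}

\begin{remark*}
On sections of an irreducible homogeneous bundle over $S^n$, each Casimir
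operator acts by a scalar which is polynomial in the conformal weight. All
these scalars vanish exactly for the bundles in the de Rham complex. Their
weights are the \emph{critical weights} of our problem.
\end{remark*}

Let $e_i$ be a basis of $\g$. For modules $\cW_1$ and $\cW_2$ on which $E$ is
diagonalizable, we call $\ka:C(\cW_1)\to C(\cW_2)$ a \emph{formal
contraction} if
$$
\ka=\sum_i\Phi^i\io_{e_i}\quad\text{with}\quad
\sum_i\Phi^i\otimes e_i\in\bigl(\Hom_\bbC(\cW_1,\cW_2)\otimes\g/\ko\bigr)^{G_0}.
$$
The next lemma is an explicit form of Wigner's lemma \cite[I.4]{BW}.

\begin{lemma}\label{homotopy}
Let $z\in\cZ_+$ and let $E$ be diagonalizable on $\cW$. Then there is a
formal contraction $\ka$ of $C(\cW)$ such that $d\ka+\ka d=z$.
\end{lemma}

\begin{proof}
The multiplication $U(\g)\otimes\g\to U(\g)\g$ is a surjection of completely
reducible modules for the adjoint action. So $z=\sum y^ie_i$ for an invariant
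tensor $\sum y^i\otimes e_i$. Put $\ka=\sum y^i\io_{e_i}$. On
$\cW\otimes\La\g^*$ we have $d=\sum e_j\,\varepsilon^j+d_\La$, where
$\varepsilon^j$ is the exterior product with the dual basis, and
$d_\La\io_{e_i}+\io_{e_i}d_\La=-\sum_j\varepsilon^j\io_{[e_i,e_j]}$. Hence
$$
d\ka+\ka d=\sum_iy^ie_i+\sum_{i,j}[e_j,y^i]\,\varepsilon^j\io_{e_i}
-\sum_{i,j}y^i\,\varepsilon^j\io_{[e_i,e_j]}.
$$
Invariance means $\sum_i[e_j,y^i]\otimes e_i=\sum_iy^i\otimes[e_i,e_j]$, so
the last two sums cancel. Finally, $\ka$ commutes with $G_0$ and anticommutes
with all $\io_{e_i}$, so it preserves $C(\cW)$.
\end{proof}

A vector field $Y$ on $M$ defines the \emph{first variation}
$V_Y:C(\cK)\to C(\cQ)$ by
$$
\int_MV_Yu\wedge u'=\int_ML_Yu\wedge u',\qquad u\in C(\cK),\ u'\in C(\cK').
$$

\begin{proposition}\label{variation}
If $\rho$ is irreducible and acyclic, there is a smooth real vector field $Y$
on $M$ such that $V_Y$ is invertible.
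\end{proposition}

\begin{proof}
We first show that for every formal contraction $\ka:C(\cK)\to C(\cQ)$ there
is a complex vector field $Y$ with $V_Y=d\ka+\ka d$. Let $A\subseteq\cK$ and
$A'\subseteq\cK'$ be the finite dimensional spaces spanned by the
coefficients of the forms in $C(\cK)$ and $C(\cK')$. By Theorem \ref{pair}
(ii), the $K_0$--equivariant map
$$
C^\infty(\Ga\backslash G)\to(A\otimes A')^*,\qquad
f\mapsto\Bigl(U\otimes U'\mapsto\int f\;U\cdot U'\Bigr)
$$
is onto. Tensor it with $\g/\ko$ and take $K_0$--invariants. We get a vector
field $Y=\sum f^ie_i$ on $M$ with $\int f^i\,U\cdot U'=\int\Phi^iU\cdot U'$,
where $e_i$ now runs over a basis of $\g/\ko$. In other words,
$$
\int_M\io_Yu\wedge u'=\int_M\ka u\wedge u',\qquad u\in C(\cK),\ u'\in C(\cK').
$$
Both spaces are stable under $d$, so Stokes' theorem gives $V_Y=d\ka+\ka d$.

It remains to choose $\ka$. If $N=0$, then $\cK=\cQ$ and we can use Lemmas
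\ref{noncrit} and \ref{homotopy} directly. In general we filter $\cK$ by the
submodules $\cK^j=\cK\cap N^j\cJ$, and $\cQ$ by the images $\cQ^j$ of
$\ker N^{j+1}$. The map $N^j$ induces isomorphisms of $\g$--modules
$$
\cQ^j/\cQ^{j-1}\cong\cK^j/\cK^{j+1}=:\cW^j .
$$
Put $\cW=\bigoplus\cW^j$. The two lemmas give a formal contraction $\ka$ of
$C(\cW)$ for which $d_\cW\ka+\ka d_\cW=z$ is invertible.

The filtrations are finite on each isotypic part of each weight space, so we
can split them $G_0$--equivariantly. This identifies both $\cK$ and $\cQ$
with $\cW$, and turns $\ka$ into a formal contraction $C(\cK)\to C(\cQ)$. The
differentials $d_\cK$ and $d_\cQ$ differ from $d_\cW$ by terms which strictly
raise, respectively lower, the index $j$. Rescaling each of the two
identifications on $\cW^j$ by the $j$th power of a suitable constant, we make
these terms as small as we wish. Then $d_\cQ\ka+\ka d_\cK$ is close to $z$,
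and so it is invertible.

Thus the polynomial $Y\mapsto\det V_Y$ is nonzero for some complex vector
field, and hence for some real one.
\end{proof}

\subsection{The value at zero}
Let $C$ be a finite dimensional graded space with exact differentials $d$ of
degree $1$ and $\io$ of degree $-1$, and put $C^\circ=\ker\io$. A choice of
volume elements on the spaces $C^{\circ k}$ gives volume elements on $C^k$
through
\begin{equation}\label{ses}
0\longrightarrow C^{\circ k}\longrightarrow C^k
\stackrel{\io}{\longrightarrow}C^{\circ\,k-1}\longrightarrow0.
\end{equation}
With $b_k$ a basis of a complement of $\ker d$ in $C^k$, we define the
torsion
$$
t(C)=\prod_k\bigl|\operatorname{vol}(db_{k-1},b_k)\bigr|^{(-1)^{k-1}}.
$$
It is independent of all choices, since each of them enters twice with
opposite exponents. It is continuous in $(d,\io)$ and multiplicative in short
exact sequences \cite{Mi}. If $L=d\io+\io d$ is invertible, we can take for
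$b_k$ a basis of $C^{\circ k}$. Then $\io\,db_k=Lb_k$ and
\begin{equation}\label{sdet}
t(C)=\prod_k\bigl|\det L|_{C^{\circ k}}\bigr|^{(-1)^k}.
\end{equation}

\begin{proposition}\label{torsion}
If $\rho$ is acyclic, then $t(C_{X_0})=1$ and
$\sum_k(-1)^k\dim C^{\circ k}_{X_0}=0$.
\end{proposition}

\begin{proof}
Filter $\cJ$ by the submodules $\ker N^j$. It suffices to prove both claims
for $C=C(\cW)$, where $\cW=\ker N^{j+1}/\ker N^j$. On $C$ the map
$\io=\io_{X_0}$ is exact, as it is exact on $\La(\g/\ko)^*$. It anticommutes
with $d$ because $N=0$ on $\cW$. So $C^\circ$ is a subcomplex, and
\eqref{ses} is an exact sequence of complexes up to a sign.

The homotopy $\ka$ of Lemma \ref{homotopy} anticommutes with $\io$, hence it
preserves $C^\circ$. Taking $z$ from Lemma \ref{noncrit}, we see that $d$ is
exact on both $C$ and $C^\circ$. This proves the second claim. By
\eqref{ses}, $t(C)$ is the product of the torsion of $C^\circ$ with the
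torsion of the same complex shifted by one degree. So it equals $1$.
\end{proof}

\begin{theorem}\label{main}
Let $\Si$ be a closed oriented hyperbolic manifold of dimension at least
three and $\rho$ an acyclic unitary representation of $\pi_1(\Si)$. Then
$X_0$ has a neighbourhood $\cU$ in the space of smooth vector fields on $M$
with the following properties.\\
(i) The fields $X\in\cU$ for which zero is not a resonance on forms
constitute an open and dense subset of $\cU$.\\
(ii) For every such $X$, the function $\zeta_X$ is regular at zero and
$|\zeta_X(0)|=\tau_\rho(M)$.
\end{theorem}

\begin{proof}
Both $\zeta_X$ and $\tau_\rho$ are multiplicative in $\rho$, so we can assume
that $\rho$ is irreducible. By (R2), $\Delta(X)=\det(L_X|_{C_X})$ is a smooth
function of $X$. It vanishes exactly when zero is a resonance.

Take $Y$ from Proposition \ref{variation} and put $X_t=X_0+tY$. Choose bases
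$u_i$ of $C(\cJ)$ and $u_j'$ of $C(\cJ')$. Up to a nonvanishing smooth
factor, $\Delta(X_t)$ is the determinant of the matrix
$$
A_{ij}(t)=\int_ML_{X_t}\Pi_{X_t}u_i\wedge u'_j .
$$
The left and right kernels of $A(0)$ are $C(\cK)$ and $C(\cK')$. For $u$ and
$u'$ in these kernels, the derivative at $t=0$ is
$$
\int_ML_Yu\wedge u'+\int_ML_{X_0}\dot\Pi u\wedge u'=\int_MV_Yu\wedge u',
$$
because $L_{X_0}u'=0$. This pairing is nondegenerate. Therefore
$\Delta(X_t)=ct^m+O(t^{m+1})$ with $c\neq0$ and $m=\dim C(\cK)$.

By continuity there are $t_0>0$ and a neighbourhood $\cU$ such that
$$
\operatorname{Re}\bigl(c^{-1}\pa_t^m\Delta(X+tY)\bigr)>0,\qquad
X\in\cU,\ 0\leq t\leq t_0 .
$$
By Rolle's theorem, $t\mapsto\Delta(X+tY)$ has at most $m$ zeros in
$[0,t_0]$. This proves (i).

For (ii), recall that $n$ is even and put
$$
\Theta(X)=|\zeta^\flat_X(0)|\;t(C_X).
$$
By (R2)--(R4), this is defined near $X_0$ and is continuous along lines. If
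$\Delta(X)\neq0$, then $\Theta(X)=|\zeta_X(0)|$ by \eqref{factor} and
\eqref{sdet}. Since $L_{X_0}$ is nilpotent on $C_{X_0}$, Proposition
\ref{torsion} gives $\zeta_{X_0}=\zeta^\flat_{X_0}$ and then
$\Theta(X_0)=|\zeta_{X_0}(0)|$. So $\Theta(X_0)=\tau_\rho(M)$ by (R6).

By (R5), the continuous function $t\mapsto\Theta(X+tY)$ is locally constant
outside a finite set, hence constant on $[0,t_0]$. Decrease $t_0$ so that
$\Delta(X_{t_0})\neq0$. Using (R5) again, shrink $\cU$ so that
$\Theta(X+t_0Y)=\Theta(X_{t_0})$ for all $X\in\cU$. Then
$$
\Theta(X)=\Theta(X+t_0Y)=\Theta(X_{t_0})=\Theta(X_0)=\tau_\rho(M)
$$
and the theorem follows.
\end{proof}

\begin{remark*}
After rescaling the fibres, the geodesic flow of any Riemannian metric close
to the hyperbolic one has its generator in $\cU$. So \eqref{fried} holds for
it whenever zero is not a resonance.
\end{remark*}

\section{Critical weights}\label{scrit}

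We now allow $\rho$ to have cohomology, and write $b_k=\dim H^k(M,\rho)$. By
(R3), the resonance at zero then cannot be removed. We shall show that for
generic contact flows it is as small as possible.

Let $\al_0$ be the contact form of $X_0$. Consider a nearby contact form
$\al$ with Reeb field $X$, and put $\om=d\al$ and $L=L_X$. The exterior
product with $\al$ and the Lefschetz operators of $\om$ commute with $L$, so
they preserve $C_X$. Thus
\begin{equation}\label{lef}
C_X=C_X^\circ\oplus(\al\wedge C_X^\circ),\qquad
C_X^\circ=\bigoplus_{k=0}^n\bigoplus_{j=0}^{n-k}\om^j\wedge R^k,
\end{equation}
where $R^k$ denotes the primitive forms of degree $k$, and $R^{n+1}=0$.

For $u\in C^\circ_X$ write $du=d_0u+\al\wedge Lu$. Then
$d_0^2=-\om\wedge L$. If $u\in R^k$, then $\om^{n-k+1}\wedge d_0u=0$, so
$d_0u=\pa u+\om\wedge\pa'u$ with $\pa u\in R^{k+1}$ and $\pa'u\in R^{k-1}$,
cf.\ \cite{TY}. Expanding $d_0^2$ we get $\pa^2=0$, $\pa'^2=0$ and
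\begin{equation}\label{L}
L=-\pa\pa'-\pa'\pa\ \text{ on }R^k,\ k<n,\qquad
L=D-\pa\pa'\ \text{ on }R^n,
\end{equation}
where the second equation defines $D$. For $u\in R^n$ one computes
$d(u-\al\wedge\pa'u)=\al\wedge Du$.

The spaces $\al\wedge C_X^{\circ j}$, $j<n$, generate an acyclic subcomplex
of $C_X$, because the product with $\om$ is injective in these degrees.
Passing to the quotient, we see that the Rumin complex \cite{Ru}
$$
R^0\stackrel{\pa}{\longrightarrow}R^1\stackrel{\pa}{\longrightarrow}\cdots
\stackrel{\pa}{\longrightarrow}R^n\stackrel{D}{\longrightarrow}R^n
$$
computes $H^k(M,\rho)$ for $k\leq n$. Let $B^k\subseteq Z^k\subseteq R^k$ be
its coboundaries and cocycles. Their dimensions are determined by the numbers
$\dim C_X^j$ and $b_j$, so these spaces vary smoothly with $\al$. By Cartan's
formula, $L$ acts by zero on $Z^k/B^k$. We need to study the smooth function
$$
a(\al)=\prod_{k=0}^n\det(L|_{B^k})\,\det(L|_{R^k/Z^k}).
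$$
It is multiplicative in $\rho$. Replacing $\rho$ by $\rho\oplus\bar\rho$, we
may therefore assume until Theorem \ref{contact} that $\rho$ is orthogonal
and all forms are real.

Let $\jmath:M\to M$ be the map $v\mapsto-v$. We call $\al$ \emph{reversible}
if $\jmath^*\al=-\al$. Then $\jmath^*$ exchanges resonant and coresonant
states. By (R1) and \eqref{lef},
$$
\be(u,v)=\int_MW(u,v),\qquad
W(u,v)=\al\wedge\om^{n-k}\wedge u\wedge\jmath^*v
$$
is a nondegenerate bilinear form on $R^k$. Since $\jmath$ changes the
orientation by $(-1)^{n+1}$, it takes the density $W(u,v)$ to the density
$W(v,u)$. So $\be$ is symmetric. Stokes' theorem gives
\begin{equation}\label{adj}
\be(\pa u,v)=\pm\be(u,\pa'v),\qquad \be(Du,v)=\pm\be(u,Dv).
\end{equation}

\begin{lemma}\label{hodge}
Let $\al$ be reversible. If $\be$ is nondegenerate on $B^k$ and on $Z^k$ for
all $k\leq n$, then $a(\al)\neq0$.
\end{lemma}

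\begin{proof}
By \eqref{adj} we have $\ker\pa'=(B^k)^\perp$ in $R^k$, and also
$\pa'R^k=(Z^{k-1})^\perp$ and $DR^n=(Z^n)^\perp$. Let $u\in B^k$ and $Lu=0$.
Then $\pa\pa'u=0$ by \eqref{L}, so $\pa'u\in Z^{k-1}\cap(Z^{k-1})^\perp=0$,
and $u\in B^k\cap(B^k)^\perp=0$. Hence $L$ is invertible on each $B^k$, and
thus on $R^k/Z^k\cong B^{k+1}$ for $k<n$. Finally, $D$ identifies $R^n/Z^n$
with $(Z^n)^\perp\subseteq\ker\pa'$. There $L=D$, which is injective since
$Z^n\cap(Z^n)^\perp=0$.
\end{proof}

The next lemma takes the place of the Casimir polynomial.

\begin{lemma}\label{nonzero}
Let $\al=\al_0$. If $u\in R^k$ is nonzero and $du=0$, then the distribution
$W(u,u)$ is nonzero.
\end{lemma}

\begin{proof}
Choose bases $\xi^i$ of $\g_{-1}^*$ and $\eta^i$ of $\g_1^*$ on which $K_0$
acts by the standard matrices, so that $\om$ is a multiple of
$\sum\xi^i\wedge\eta^i$. This gives horizontal forms a bidegree $(p,q)$ and a
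Euclidean product. The map $\jmath$ lifts to the right translation by an
element $g_\jmath\in G$. Up to a sign, this element exchanges $\xi^i$ with
$\eta^i$ and applies a reflection $\varrho\in O(n)$. Hence, on primitive
forms,
$$
W(u,u)(g)=\sum_{p+q=k}c_{pq}\,
\bigl\langle u^{p,q}(g),\varrho\,u^{p,q}(gg_\jmath)\bigr\rangle\;
\al_0\wedge\om^n,\qquad c_{pq}\neq0 .
$$
As $Lu=0$, the coefficients of $u$ belong to $\cK$. For fixed $k$, different
bidegrees give different eigenvalues of $E$. So we can write
$u=\sum U_\nu s_\nu$, where the $U_\nu$ are linearly independent real
elements of a resonant module, and the $s_\nu$ are constant primitive forms
of pure bidegree with values in $\bbR^r$.

Assume $W(u,u)=0$. Let $p$ be maximal with $u^{p,q}\neq0$, and let $S\neq0$
be the span of the $s_\nu$ of this bidegree. Theorem \ref{pair} (i) gives
\begin{equation}\label{iso}
\langle S,\varrho S\rangle=0 .
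\end{equation}
Since $S$ is $K_0$--invariant, \eqref{iso} holds for every reflection
$\varrho$.

We claim that $s\mapsto\xi\wedge s$ is injective on $S$ for every nonzero
$\xi\in\g_{-1}^*$. We may take $\xi=\xi^1$. If $\xi^1\wedge s=0$, every
monomial of $s$ contains $\xi^1$. Contracting this equation with $\om$ and
using that $s$ is primitive, we find that no monomial contains $\eta^1$. So
the reflection in the first coordinate sends $s$ to $-s$, and $s=0$ by
\eqref{iso}.

The part of $du=0$ of bidegree $(p+1,q)$ reads
$\sum\xi^i\wedge e_iu^{p,q}=0$, with $e_i\in\g_{-1}$ dual to $\xi^i$. By the
claim, this system for the $S$--valued distribution $u^{p,q}$ has injective
symbol at all nonzero covectors annihilating $\p$. These contain the wave
front set, so $u^{p,q}$ is smooth. Its coefficients are then bounded
eigenfunctions of $E$ with the real eigenvalue $q-p$. Thus $p=q$, and the
coefficients are constant by the Mautner phenomenon. So $S$ consists of
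$K_0$--invariant primitive forms of bidegree $(p,p)$.

The scalar $K_0$--invariant forms of this bidegree are spanned by $\om^p$
and, if $2p=n$, by the form given by the Hodge star. The primitive ones span
at most a line. Hence $\varrho$ acts on $S$ by a sign, which contradicts
\eqref{iso}.
\end{proof}

\begin{proposition}\label{finite}
There is $f\in C^\infty(M,\bbR)$ with $\jmath^*f=f$ such that
$t\mapsto a(e^{tf}\al_0)$ has a nonzero Taylor series at $t=0$.
\end{proposition}

\begin{proof}
For $\jmath^*f=f$, the forms $\al_t=e^{tf}\al_0$ are reversible and have the
same kernel. We identify primitive forms with their restrictions to this
kernel. The Rumin complex of all distributional forms, and so the notions of
cocycle and coboundary, do not depend on $t$. The projectors $\Pi_t$ act on
this complex, and
$$
\be_t(u,v)=\int_Me^{(n-k+1)tf}\,W(u,v)
$$
with $W$ defined by $\al_0$.

Let $V_t$ be one of the spaces $B^k$, $Z^k$ for $\al_t$, and let $V$ be the
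radical of $\be_0$ on $V_0$. For small $t$, the map $\Pi_t:V_0\to V_t$ is an
isomorphism. If $u,v\in V$, then $\Pi_0\dot\Pi u\in V_0$, so
$\be_0(\dot\Pi u,v)=\be_0(\Pi_0\dot\Pi u,v)=0$. Consequently
$$
q_f(u,v):=\frac{d}{dt}\Big|_{t=0}\be_t(\Pi_tu,\Pi_tv)
=(n-k+1)\int_Mf\,W(u,v).
$$

Every $u\in V$ is a cocycle orthogonal to $B^k$. So $\pa'u=0$, then $Lu=0$ by
\eqref{L}, and therefore $du=0$. The density $W(u,u)$ is $\jmath$--invariant.
By Lemma \ref{nonzero}, for each nonzero $u\in V$ there is thus a
$\jmath$--invariant $f$ with $q_f(u,u)\neq0$.

Choose $f$ such that $q_f$ has maximal rank. If $u\neq0$ were in its radical
and $q_{f'}(u,u)\neq0$, then $q_{f+\epsilon f'}$ would have larger rank for
small $\epsilon\neq0$. So $q_f$ is nondegenerate. As $\det q_f$ is polynomial
in $f$, one function $f$ works for all the spaces $B^k$ and $Z^k$. For this
$f$, the Gram determinant of $\be_t$ on each $V_t$ vanishes at $t=0$ to the
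finite order $\dim V$.

Now choose frames of the spaces $R^k$, smooth in $t$ and adapted to
$B^k\subseteq Z^k$, and replace all matrices by their Taylor series. The
relations \eqref{L} and \eqref{adj} and the assumptions of Lemma \ref{hodge}
then hold over the field $\bbR((t))$. The proof of that lemma is linear
algebra valid over this field, and the proposition follows.
\end{proof}

\begin{theorem}\label{contact}
Let $\Si$ be a closed oriented hyperbolic manifold of dimension $n+1\geq3$
and $\rho$ any unitary representation of $\pi_1(\Si)$. For all $\al$ in an
open and dense subset of a neighbourhood of $\al_0$, the Reeb field $X$ has
the following properties.\\
(i) Every generalized resonant form $u$ at zero with $\io_Xu=0$ is closed. In
particular, $L_Xu=0$.\\
(ii) For $k\leq n$, the space of such forms which are primitive of degree $k$
maps isomorphically onto $H^k(M,\rho)$.\\
(iii) The order of vanishing of $\zeta_X$ at zero is given by \eqref{order}.
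\end{theorem}

\begin{proof}
By Proposition \ref{finite}, some derivative $\pa_t^ma(e^{tf}\al)|_{t=0}$ is
nonzero for $\al=\al_0$, and hence for all nearby $\al$. So the open set
$\{a\neq0\}$ is dense near $\al_0$.

Assume $a(\al)\neq0$. Then the generalized kernel $R^k_0$ of $L$ on $R^k$ is
a complement of $B^k$ in $Z^k$. Thus $\dim R_0^k=b_k$, and $\pa$, $D$ and $L$
vanish on these spaces. The dual spaces of primitive coresonant forms at zero
have the same dimensions $b_k$. Their Rumin complex computes
$H^k(M,\rho^*)$, of dimension $b_k$, so its differentials vanish too. By
Stokes' theorem, $\pa'$ on $R^k_0$ is the transpose of such a differential up
to a sign. Hence $d=0$ on $R_0^k$.

This proves (ii), and (i) follows from \eqref{lef}. Finally, each $R_0^k$
occurs in $C_X^\circ$ exactly $n+1-k$ times, always in degrees of the parity
of $k$. So (iii) follows from \eqref{factor}.
\end{proof}

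\begin{remark*}
For acyclic $\rho$, the flows in Theorem \ref{contact} have no resonance at
zero. By Theorem \ref{main} (ii), formula \eqref{fried} therefore holds also
for generic \emph{contact} flows near $X_0$.
\end{remark*}

\section{Comparison with related results}

The closest result to Theorem \ref{main} is \cite[Theorem 3]{DGRS}, which
treats $n=2$. There the complex $C_{X_0}$ vanishes, so the conclusion holds
for all nearby flows. We do not assume that $C_{X_0}$ vanishes, and we allow
Jordan blocks. To our knowledge the theorem is new for every even $n\geq4$.
Combining a zeta function with the torsion of the resonant complex, as in our
function $\Theta$, is an idea of Chaubet and Dang \cite{CD}. They proved that
the resulting dynamical torsion is locally constant on contact Anosov flows.
This alone does not give \eqref{fried} when zero is a resonance. Infinitesimal
characters also play a central role in Shen's proof for locally symmetric
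spaces \cite{Sh}.

Theorem \ref{contact} is \cite[Conjecture 1]{CDDP} near hyperbolic geodesic
flows, with a unitary twist. The case $n=2$, with trivial $\rho$, is treated
in \cite{CDDP}. The multiplicity on one--forms for $n\neq2$ was determined by
K\"uster and Weich \cite{KW}. From \cite{CDDP} we have taken the use of the
first variation and of the involution $\jmath$, and the passage from
nonvanishing products to generic nondegeneracy. That paper describes all the
resonant forms of $X_0$ explicitly, which Theorem \ref{pair} allows us to
avoid. On the other hand, for $n=2$ it also covers generic conformal changes
of the metric. We have no such statement in higher dimensions.

Our construction resembles that of \cite{Si}, on the flat model only.
There are two differences. Our tractor fields are contracted at two distinct
points of the sphere. And the Casimir polynomial, which in \cite{Si} produces
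the lifts, is here what the contraction is made to produce. The quantization
itself appears in Example \ref{exquant}.

\section{Examples}

\begin{example}
Acyclic unitary representations exist for every even $n$, by the standard
argument with Galois conjugation. Let $\Ga\subseteq G$ be a torsion--free
subgroup of finite index in the orthogonal group of
$x_0^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$ over $\mathbb{Z}[\sqrt2]$. The Cartan
involution exchanges the two irreducible summands of
$\La^{(n+2)/2}\bbC^{n+2}$, so this representation of $\Ga$ is acyclic
\cite[II.6.12 and Chapter VII]{BW}. Its conjugate under
$\sqrt2\mapsto-\sqrt2$ is still acyclic and factors through the compact group
$SO(n+2)$. Theorem \ref{main} applies to it.
\end{example}

\begin{example}\label{exquant}
The conformally invariant quantization shows how zero becomes a resonance of
$X_0$ for reasons unrelated to cohomology. Let $\cE[w]$ denote densities of
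conformal weight $w$ on $S^n$, and let $1\leq\ell\leq n/4$ be an integer.
Assume the $\rho$--twisted Laplacian on $\Si$ has the eigenvalue
$2\ell(n-2\ell)$. By Helgason's theorem, an eigenfunction is the Poisson
transform of a nonzero $\rho$--equivariant distributional section $\sigma$ of
$\cE[\delta']\otimes\bbC^r$, where $\delta'=2\ell-n$.

The critical weights for the leading term $\sigma\Delta^\ell$ are $j-1$ and
$j-n/2$ with $1\leq j\leq\ell$, see \cite[Theorem 3.3]{Si}. Since
$\delta'\leq-n/2$ is not among them, we get an equivariant operator
$Q^\sigma:\cE[\ell]\to\cE[\ell-n]\otimes\bbC^r$ with this leading term. The
kernel $|x-y|^2$ is invariant, of weight one in each variable. So
$$
u=|x-y|^{-2\ell}\,Q^\sigma_x\bigl(|x-y|^{2\ell}\bigr)\,
dx^1\wedge\dots\wedge dx^n
$$
is an equivariant $n$--form on the space of geodesics $\{x\neq y\}$, and it is
smooth in $y$. It is nonzero, because $Q_x^\sigma(|x-y|^{2\ell})$ is a
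polynomial in $y-x$ whose constant term is a nonzero multiple of $\sigma$.
Its pull--back to $M$ is a resonant form at zero. For instance, this happens
on a hyperbolic $5$--manifold whenever $4$ is an eigenvalue.
\end{example}

\begin{example}
Let $\rho$ be trivial. We can evaluate \eqref{order} using the Gysin sequence
and Poincar\'e duality. If $\dim\Si$ is even, the generic order of vanishing
is
$$
-\tfrac12\dim\Si\cdot\chi(\Si),
$$
which extends the formula of \cite{DZ2} for surfaces. If $\dim\Si=n+1$ is
odd, it is
$$
1+\sum_{k=0}^{n/2}(-1)^k(n+1-2k)\,b_k(\Si).
$$
For $n=2$ we recover the value $4-b_1(\Si)$ from \cite{CDDP}. For $n=4$ we
obtain $6-3b_1(\Si)+b_2(\Si)$, whereas the order for $X_0$ itself is
$6-4b_1(\Si)+2b_2(\Si)$ by \cite{Fr1}.
\end{example}

\end{document}
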